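\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\ot}{\otimes}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title{Generic Quadratic Algebras from Weighted Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Golod--Shafarevich inequality bounds from below the Hilbert series of an algebra with $n$ generators and $d$ quadratic relations. Anick conjectured that a generic such algebra attains the bound. We prove this for all sufficiently large $n$, for every $d$ and over every infinite field. In particular we find the exact degree in which a generic quadratic algebra vanishes and the exact degree in which it ceases to be Koszul. The proof degenerates the algebra, one degree at a time, to modules described by rooted forests. Its only outside ingredient is a lower bound for a linear form in two logarithms.
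\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an infinite field and $V$ a vector space whose basis consists of $n$ \emph{letters}. A tuple $R=(r_1,\dots,r_d)$ of elements of $V\ot V$ defines the quadratic algebra $A(R)=T(V)/(R)$. Write
$$(1-nt+dt^2)^{-1}=\sum_{k\ge0}a_kt^k,$$
and let $|(1-nt+dt^2)^{-1}|$ be this series with all coefficients from the first nonpositive one onward replaced by $0$. By the theorem of Golod and Shafarevich \cite{GS,PP}, the Hilbert series of $A(R)$ is coefficientwise at least $|(1-nt+dt^2)^{-1}|$. In each degree the least dimension is attained on a dense open set of tuples $R$, and we call it the generic dimension. Anick \cite{An} conjectured that the generic dimensions are exactly those given by the bound, and proved this for $d\le n^2/4$ and for $d\ge n^2/2$.

The range in between has been approached through explicit examples. Wisliceny \cite{W} found finite dimensional algebras with about $n^2/4+n/2$ relations. Iyudu and Shkarin lowered this to $\lfloor (n^2+n)/4\rfloor+1$ in \cite{IS2}. They proved the conjecture for $d\ge4(n^2+n)/9$ in \cite{IS1}, and settled the vanishing of the fifth component in \cite{IS4}. In \cite{IS3} they found the number of relations needed to make $A_k=0$, up to an error of order $n$. A related problem, in which the relations may vary with their position in a word, is studied in quantum information theory \cite{CM,HLSZ}.

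The conjecture is also a question about the Koszul property. It says that the complex $0\to A\ot F^d\to A\ot V\to A\to F\to0$ stays exact for as long as dimensions permit. For quadratic algebras attached to regular CW complexes, Cassidy, Phan and Shelton \cite{CPS} decided exactness questions of this kind by reading them off from the cells. A generic algebra comes with no such combinatorial object. The purpose of this paper is to supply one, by degeneration.

\begin{thm}\label{main}{\rm(See Theorem \ref{critical})}
There is an effectively computable $n_0$ with the following property. For every $n\ge n_0$, every $d$ and every infinite field, the generic quadratic algebra with $n$ generators and $d$ relations has Hilbert series $|(1-nt+dt^2)^{-1}|$.
\end{thm}

We have not computed $n_0$, and the conjecture remains open for the finitely many smaller $n$. The first consequence below is conjectured, for all $n$, at the end of \cite{IS3}.

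\begin{cor}\label{nilp}
Let $n\ge n_0$ and $k\ge2$. There is a quadratic algebra with $n$ generators, $d$ relations and $A_k=0$ if and only if
$$d\ \ge\ d_k:=\frac{n^2}{4\cos^2(\pi/(k+1))}.$$
\end{cor}

\begin{cor}\label{koszul}
Let $n\ge n_0$ and $n^2/4<d\le n^2/2$, and let $k$ be the first index with $a_k<0$. For generic $A$ we have $\Ext_A^{i,j}(F,F)=0$ whenever $i\ne j<k$, while $\dim\Ext_A^{3,k}(F,F)=-a_k$.
\end{cor}

The proof has two parts. We first allow different relations in different degrees. We choose them so that each graded piece has a basis indexed by the vertices of a forest with very few isomorphism types of subtrees. Surplus relations are passed along the edges, and exactness becomes a count on trees. We then combine all these systems of relations into a single tuple $R$, by arranging that each relation, whenever it changes, moves to lower letters in an order on the alphabet. This use of an order is in the spirit of the raising systems of \cite{W,IS2,IS3}, and the sequence $\nu_l$ below appears, in another normalization, in \cite{IS3}.

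Section 2 collects numerical facts and Section 3 constructs the forests. Section 4 attaches modules and relations to them and carries out the count. Section 5 combines the relations. The main theorems are proved in Section 6.

\section{Numerical preliminaries}

From now on $n$ is large, and the constants implied by $O(\cdot)$ are absolute. If $d>n^2/4$ and $\cos\theta=n/(2\sqrt d)$ with $0<\theta<\pi/2$, then $a_j=d^{j/2}\sin((j+1)\theta)/\sin\theta$. Hence $a_1,\dots,a_k$ are all positive if and only if $d<d_k$. Since $\tan\theta\ge\sqrt3/n$, the first index with $a_k\le0$ is at most $2n$.

Through Section 5 we fix $k$ with $3\le k\le2n$ and a sign $\ve=\pm1$. We put $d=\lceil d_k\rceil$ if $\ve=1$ and $d=\lfloor d_k\rfloor$ if $\ve=-1$, and we assume $d>n^2/4$. The sign $\ve=1$ will be used to prove vanishing, and $\ve=-1$ to prove that relations are independent. Set
$$\delta=\ve(d-d_k),\qquad J=\lceil(\log n)^2\rceil,\qquad I=J+1,\qquad l_0=J+5,\qquad s=J^5,\qquad f=J^7.$$

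We use the following case of the theorem of Baker and W\"ustholz \cite{BW}. Let $\xi_1,\xi_2\ne0,1$ lie in a quadratic field and have naive heights at most $H_1,H_2\ge e$. Let $b_1,b_2$ be integers of absolute value at most $b\ge e$, and let $\Lambda=b_1\log\xi_1+b_2\log\xi_2$, with principal logarithms. If $\Lambda\neq0$, then $\log|\Lambda|\ge-C\log H_1\log H_2\log b$, for an effective absolute constant $C$.

\begin{lemma}\label{baker}
If $k>5$, then $\delta\,(n/5)^J\ge n$.
\end{lemma}

\begin{proof}
Put $\vartheta=\pi/(k+1)$. For $k>5$ the number $d_k$ is irrational, so $\theta\ne\vartheta$. The number $e^{2i\theta}$ is a root of $dX^2-(n^2-2d)X+d$. Apply the theorem to $\Lambda=(k+1)\log e^{2i\theta}-2\log(-1)=2i(k+1)(\theta-\vartheta)$. We get $\log|\Lambda|\ge-O((\log n)^2)$. Finally,
$$\delta=\tfrac14n^2|\tan^2\theta-\tan^2\vartheta|\ge\tfrac14n^2\vartheta\,|\theta-\vartheta|\ge|\Lambda|/20.\qedhere$$
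\end{proof}

Define $\nu_l=\sqrt{d_k}\,\sin((l+1)\vartheta)/\sin(l\vartheta)$ for $1\le l\le k$, where $\vartheta=\pi/(k+1)$. For $l<k$ put
$$c_l=d_k/\nu_l,\qquad p_l=\lfloor\nu_l\rfloor-20J.$$
Then $\nu_1=n$, $\nu_{l+1}=n-c_l$ and $\nu_k=0$. The $\nu_l$ decrease, the $c_l$ increase, and both exceed $n/4$ for $l<k$.

\begin{lemma}\label{slopes}
Let $\Delta_l=\nu_l-\nu_{l+1}$.

{\rm(1)} $\Delta_l\ge n/(2l(l+1))$, $\Delta_{k-2}\ge n/12$ and $\Delta_{l+1}\le3\Delta_l$.

{\rm(2)} The integers $\lfloor\nu_l\rfloor$ take $O(\sqrt n)$ distinct values.
\end{lemma}

\begin{proof}
Part (1) follows from $\Delta_l=\sqrt{d_k}\,\sin^2\vartheta/(\sin(l\vartheta)\sin((l+1)\vartheta))$. We also have $\Delta_l=(\nu_l^2-n\nu_l+d_k)/\nu_l\ge(\nu_l-n/2)^2/n$. So only $O(\sqrt n)$ indices satisfy $|\nu_l-n/2|\ge\sqrt n$, which gives (2).
\end{proof}

\section{Weighted forests}

We construct a rooted forest $\G_l$ for each \emph{level} $l=1,\dots,k$. For $l<k$, a vertex $\alpha$ of $\G_l$ has an \emph{age} between $0$ and $J$, and it \emph{owns} $m(\alpha)$ \emph{cells}. Two of these are \emph{top} cells and $p_l$ are \emph{bulk} cells. The other $e(\alpha)$ are \emph{private}. Top and private cells are called \emph{special}. The bulk cells of every vertex are indexed by one ordered set $U_l$, with a distinguished element $o$. The cells of level $l$ are the vertices of $\G_{l+1}$.

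Let $|\alpha|$ be the number of vertices in the subtree of $\alpha$. The \emph{weight} $w(\alpha)$ is the sum of $\nu_l-m(\beta)$ over the vertices $\beta$ of this subtree.

The \emph{standard tree} on a finite ordered set has the lower median as root. Its branches are the standard trees on the elements below and above that median.

\begin{defn}\label{forest}
The forest $\G_1$ is a single vertex of age $0$ with $m=n$. Given $\G_l$ with $l\le k-2$, let $\hat\alpha$ be the first top cell of $\alpha$. The edges and ages of $\G_{l+1}$ are as follows.

(a) If $\alpha$ has age $j<J$, then $\hat\alpha$ has age $j+1$. For each child $\beta$ of $\alpha$, we make $\hat\beta$ a child of $\hat\alpha$.

(b) If $\alpha$ has age $J$, then $\hat\alpha$ has age $0$. For each child $\beta$ of $\alpha$ we choose a private cell of $\alpha$, called a \emph{cap}. It becomes a root, with the single child $\hat\beta$ and the same age as $\hat\beta$.

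(c) In both cases $\hat\alpha$ receives three more children. They are the bulk cell $o$ of $\alpha$, the root of the standard tree on the other bulk cells, and the root of a standard tree on the remaining cells of $\alpha$. All vertices in these three branches have age $0$.

Working up from the leaves, we choose the integers $m$ so that $-3/2\le w<-1/2$ at every vertex that is not a root. At a root we require $0\le\ve w<1$ on the levels up to $J+1$, and $1\le\ve w<2$ on later levels. On level $k$ there are no edges or caps, and $m=w=0$.
\end{defn}

For $\alpha\in\G_l$ with $l<k$, the definition of weight gives
\begin{align}
m(\alpha)&=\nu_l-w(\alpha)+\sum_\beta w(\beta),\label{w1}\\
\sum_\gamma\bigl(\nu_{l+1}-m(\gamma)\bigr)&=w(\hat\alpha)+\sum_\kappa w(\kappa)-\sum_\beta w(\hat\beta).\label{w2}
\end{align}
Here $\beta$ runs over the children of $\alpha$, $\gamma$ over its cells and $\kappa$ over its caps.

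The \emph{run} of a vertex is $0$ unless it is the cell $o$ of its owner. In that case it is one more than the run of the owner. A vertex is \emph{rare} if its run is at least $I$. Let $\omega_l$ be the unique vertex of $\G_l$ with run $l-1$. We call it \emph{marked} if $l\le I+2$.

The \emph{type} of a vertex records whether it is a root, together with the isomorphism class of its subtree, including ages, marks and the numbers $m$. All choices are made to depend only on types. Thus the type of $\alpha$ determines the types of its cells.

\begin{lemma}\label{types}
Let $l<k$.

{\rm(1)} Each vertex of $\G_l$ has at most $3J+3$ children, and $15J\le e(\alpha)\le20J+1$.

{\rm(2)} There are $O(J^3)$ types on level $l$.

{\rm(3)} Let $\alpha$ have age $J$ and be either a non-root or the root of $\G_{J+1}$. Then $\alpha$ has a child $\beta$ of age $J-1$ with $|\beta|\ge(n/5)^J$.

{\rm(4)} Each tree of $\G_l$ contains at most one rare vertex, and there are none if $l\le J+1$.
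\end{lemma}

\begin{proof}
(1) A vertex of age $0$ has at most three children, a cap has one, and each step (a) adds three. The bounds on $e(\alpha)$ follow from \eqref{w1}. In particular there are enough private cells for (b).

(2) The subtrees of a standard tree have at most two sizes at each depth. So there are $O(J)$ types of age $0$ other than caps. Applying $\alpha\mapsto\hat\alpha$ at most $J$ times gives $O(J^2)$ types, and these include all non-roots. Hence each level creates $O(J^2)$ types of caps, and each of these is continued for at most $J$ levels.

(3) No child is older than its parent. So if $\beta$ has age less than $J$, the subtree of $\hat\beta$ consists of all cells owned by the subtree of $\beta$. Apply this $J-1$ times to the standard tree on the bulk cells that was attached to the predecessor of $\alpha$ of age $1$.

(4) Leave aside a cap and the vertices descended from it through ownership. These have run at most $J$. The rest of the tree descends from one subtree of age $0$, at most $J$ levels earlier. That subtree contains at most one cell $o$, and a rare vertex must come from this cell by taking the cell $o$ at every step. The last statement is clear.
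\end{proof}

\section{Modules and relations attached to the forests}

\subsection*{Letters}
We divide the alphabet into the letters $o$ and $z$, a \emph{core} of $\lfloor n/10\rfloor$ letters, \emph{counter} letters $y_i,y_i'$ for $1\le i\le I$, a set $B$ of $\lfloor n^{2/3}\rfloor$ letters, and the remaining \emph{main} letters. The pair $\{y_i,y_i'\}$ is called \emph{slot} $i$.

The levels below $k$ are grouped into \emph{epochs}. Each level $l\le l_0$ is an epoch by itself. The epochs after $l_0$ are \emph{late}. A new one begins at $l_0+1$, whenever $\lfloor\nu_l\rfloor\ne\lfloor\nu_{l-1}\rfloor$, and whenever the current epoch has reached length $L=\lfloor n/(100f)\rfloor$. By Lemma \ref{slopes} there are $O(\sqrt n)$ epochs, and level $k-1$ is an epoch by itself. For each late epoch we take from $B$ a new set of $s+10$ letters, said to be \emph{born} in that epoch, and one more letter, its \emph{sink}.

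On levels $l\ge l_0$ the letters are linearly ordered so that
$$B<z<o<\text{core}<y_1'<y_1<\dots<y_I'<y_I<\text{main}.$$
Within $B$, the letters of later epochs are lower, and the sink is the lowest letter of its epoch. On levels $l<l_0$ we move $B$ to lie between $y_I$ and the main letters.

The set $U_l$ consists of:
\begin{itemize}
\item the letter $o$, the core and the $I$ slots;
\item the set $B$ if $l<l_0$, and otherwise $z$ and all letters born so far;
\item as many of the lowest main letters as are needed to make $|U_l|=p_l$.
\end{itemize}
Let $S_l$ be the next $s$ main letters. For $l=1$, let it be all $20J-I-1$ remaining main letters. In a late epoch, the main letter following $S_l$ is the \emph{source}.

A letter is \emph{idle} on level $l<k$ if it is not $z$, the source or the sink, and occurs in neither $U_l$ nor $S_l$. All letters are idle on level $k$. Let $D_l$ be the set of letters that are idle on level $j+1$ for every $j$ in the epoch of $l$. We also write $D_l$ for its span. We fix distinct main letters $v,v_1,\dots,v_{l_0}\in D_1$.

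\begin{lemma}\label{letters}
{\rm(1)} If a new epoch begins at $l+1<k$, the number of main letters in $U_{l+1}$ is smaller than in $U_l$ by at least $s+10$. A main letter that is idle remains idle.

{\rm(2)} We have $|D_l|=c_l+O(s)$. Only $O(s)$ letters lie outside $D_l$ and $U_{l+1}$, where $U_k=\emptyset$.

{\rm(3)} For $2\le l\le\min(l_0,k-1)$, at least $n/(3J^2)$ main letters lie in $D_l\setminus D_{l-1}$.
\end{lemma}

\begin{proof}
Up to level $l_0+1$, the numbers $p_l$ drop by at least $n/(2(J+6)^2)-1$ at each step, which is far more than $|B|+s$. This gives (3), and (1) in that range. Later, (1) holds because of the births. For (2), note that if an epoch has more than one level, then $p_l$ drops by at most $4$ at its end, by Lemma \ref{slopes}.
\end{proof}

\subsection*{Modules}
At a vertex $\alpha\in\G_l$ with $l<k$, certain letters \emph{label} cells. Such letters are \emph{live} at $\alpha$.

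A bulk cell is labelled by its letter. The cell of slot $i$ is labelled by $y_i'$ if the run of $\alpha$ is at least $i$, and by $y_i$ otherwise.

The special cells of $\alpha$, and the top cells of its children, are labelled bijectively by a set $S(\tau)$ of letters depending on the type $\tau$ of $\alpha$. These sets are disjoint and lie in $S_l$, with one exception. For the marked type, $z$ and the $y_i'$ with $i\ge l$ also belong to $S(\tau)$, and they label private cells. These $y_i'$ are live at no other vertex. By Lemma \ref{types} there is room in $S_l$.

Finally, one private cell of $\alpha$, fixed for each type, may carry further labels, called \emph{aliases}. If $l<l_0$ and $\alpha$ is unmarked, the alias is $z$. In a late epoch the aliases are the source and the sink.

Let $W_l$ be the vector space with basis the vertices of $\G_l$. Let $g$ assign a nonzero scalar to each pair $(\tau,x)$ of a type and a letter. Define $\mu_g:W_l\ot V\to W_{l+1}$ by sending $\alpha\ot x$ to $g(\tau,x)$ times the cell labelled by $x$ at $\alpha$, and to $0$ if $x$ is not live. Let $K_l=K_l(g)$ be the kernel. On level $k$ no letter is live, and $K_k=W_k\ot V$.

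The space $K_l$ has a basis of \emph{basic relations}, with $n-m(\alpha)$ of them at each vertex $\alpha$:
\begin{itemize}
\item a \emph{kill} $\alpha\ot x$ for each letter $x$ that is not live;
\item a two-term \emph{tie} for each label of a top cell of a child, relating it to the child's own label for that cell;
\item a two-term tie for each alias, relating it to the label in $S(\tau)$ of the same cell.
\end{itemize}
The coefficients of a tie depend only on $g$ and on the types involved.

\subsection*{Rows}
Fix $l<k$ and a choice of scalars $g'$ on level $l+1$. We now list $d$ \emph{rows}, which are templates for relations. A row has a \emph{support}, which is a set of monomials $x\ot x'$. At each vertex of $\G_l$ it has an \emph{effect}, which is an element of $W_{l+1}\ot V$ specified up to a scalar. In an effect, a left letter stands for the cell that it labels. The aim is that the effects should produce $K_{l+1}(g')$.

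A row is \emph{free} at a vertex of type $\tau$ if its effect there is a general element of $S(\tau)\ot D_l$. Its coefficients depend only on the row and on $\tau$, and its support contains all the monomials involved.

\medskip
(R1) \emph{Plain rows} $u\ot x$, for $u\in U_l$ and $x\in D_l$. The effect is the corresponding kill. For a slot, the support contains both $y_i\ot x$ and $y_i'\ot x$. If $l<k-1$ we omit the rows with $u$ a slot and $x=v$, except that we keep the one for slot $I$ when $\ve=-1$.

(R2) \emph{Counter rows}, present when $l<k-1$. They are
$$o\ot y_1,\qquad y_i\ot v+o\ot y_{i+1},\qquad y_i'\ot v+o\ot y'_{i+1}\qquad(1\le i<I),$$
together with $y_I\ot v+o\ot o$ when $\ve=1$. The effect is the first term if its left letter is live, and the second term otherwise.

(R3) \emph{Bulk rows.} There is one for each basic relation at a bulk cell whose letter is not in $D_l$. At the cell $o$ we exclude the counter letters and the letters of $S_{l+1}$. These relations are the same for all unmarked owners, and they are the effects of the rows. A slot again contributes both of its letters to the support, except that $y_i'$ is left out when $i\ge l$. At a marked vertex the effects are the same, with one exception. The row that ties the alias $z$ at the cell $o$ has instead the effect $z\ot v_l$. We call this row the \emph{$z$-tie}.

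(R4) \emph{Typed rows}, present when $l<k-1$. Each has at most one term with a bulk cell on the left. Its other terms have left letters in the sets $S(\tau)$, and so can be prescribed separately for each type. There are three sorts.
\begin{itemize}
\item For each $x\in S_{l+1}$ there is one row with the term $o\ot x$. At $\alpha$ it kills $x$ at the cell $o$ if $x$ is not live there. It ties $x$ to the corresponding letter of $\hat\alpha$ if $x$ labels a top cell there. Otherwise it is free.
\item Two rows tie the root of the standard tree on the bulk cells to $\hat\alpha$.
\item A further $O(J^6)$ rows supply, one each, all other basic relations at special cells of $\alpha$ whose letters are not in $D_l$. Those not needed in a given type are free there. This includes the ties to $\hat\beta$ for children $\beta$, since $\hat\beta$ has a label at $\alpha$.
\end{itemize}

(R5) \emph{Reservoir rows.} For $l<l_0$ these are the rows $z\ot v_j$ with $j<l$. On the level $j$ steps after the start of a late epoch, there are $f(L-j)$ rows whose effect is a general element of $\text{source}\ot D_l$. There are also $fj$ rows whose effect is a general element of $\text{sink}\ot D_l$.

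(R6) If $\ve=1$ and $I<l<k-1$, there is one \emph{spare row}. Its effect is $y_I'\ot v$ at rare vertices, and it is free elsewhere. All remaining rows are \emph{pool rows}, which are free everywhere. In a late epoch their support is $S_l\ot D_l$.

\begin{rmk}
In Section 5 a row can be reused only by moving to lower letters, so the rows on the lowest letter have nowhere to go. The aliases $z$ and the sinks give them a place to go. At the vertex $\omega_1$ all letters are independent, so it has no alias, and the marked vertices inherit this defect. The counter rows serve to end the line of marked vertices when $\ve=1$.
\end{rmk}

\begin{lemma}\label{count}
The rows of kinds {\rm(R1)--(R4)} number $c_lp_l+O(J^6)$. Suppose $l\ge l_0$ and consider the lowest $N$ elements of $U_l$. The rows having one of these among their left letters number $c_lN+O(s)$. So do the rows having no other left letters.
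\end{lemma}

\begin{proof}
A bulk cell $\gamma$ has $n-m(\gamma)=c_l+\nu_{l+1}-m(\gamma)$ basic relations. By \eqref{w1} on level $l+1$, the sum of $\nu_{l+1}-m(\gamma)$ over an initial segment telescopes. What is left is a sum of $\pm w$ over the edges leaving the segment, and a standard tree has $O(\log n)$ such edges. The cell $o$, the counter rows, the spare row and the typed rows of the first two sorts contribute errors $O(s)$.
\end{proof}

Since $d-c_lp_l=c_l(\nu_l-p_l)+O(1)$, the number of pool rows is positive and is $O(Jn)$.

\begin{prop}\label{rank}
Let the coefficients of the free and reservoir rows be general.

{\rm(1)} If $\ve=-1$, the effects of all rows at all vertices of $\G_l$ are linearly independent elements of $K_{l+1}$.

{\rm(2)} If $\ve=1$, their span contains every basic relation of $K_{l+1}$, except possibly the tie of $z$ at $\omega_{I+3}$ when $l=I+2$. If $l=I+1<k-1$, it also contains $\omega_{I+2}\ot o$.
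\end{prop}

\begin{proof}
Write $c=c_l$ and $D=D_l$. Let $K''\subset K_{l+1}$ be spanned by the kills $\gamma\ot x$ with $\gamma$ special and $x\in D$.

Consider first the counter rows at a vertex where exactly one of $y_i,y_i'$ is live, with $i<I$. One row of the $i$th pair kills $v$ at the cell of slot $i$. The other kills, at the cell $o$, whichever of $y_{i+1},y'_{i+1}$ should not be live there. At the marked vertex with $i\ge l$, both letters are live. Both rows then kill $v$, and $y_{i+1},y_{i+1}'$ both survive at $\omega_{l+1}$, as they should. Similarly, the $z$-tie leaves $z$ untied at $\omega_{l+1}$.

It follows from the list that each basic relation outside $K''$ is the effect of exactly one row, taken at the owner of its cell. All other effects lie in $K''$. There are two exceptions, both at rare vertices. When $\ve=1$ and $l<k-1$, the last counter row has the additional effect $o\ot o$ at each rare vertex. When $l=I+2<k-1$, the tie of $z$ at the unmarked vertex $\omega_{I+3}$ is not produced. So it remains to show that the effects lying in $K''$ span it when $\ve=1$, and are independent when $\ve=-1$.

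For $\alpha\in\G_l$ let $P_\alpha$ be the span of its two top cells, tensored with $D$. Let $\chi(\alpha)$ be the dimension of the image of $P_\alpha$ modulo the effects in $K''$ from the subtree of $\alpha$. The cells labelled by $S(\tau)$ at $\alpha$, tensored with $D$, span a space $Q_\alpha$ modulo the effects from vertices strictly below $\alpha$. We have
$$\dim Q_\alpha=(e(\alpha)+2)|D|+\sum_\beta\chi(\beta).$$
Let $\eta(\alpha)$ be $\dim Q_\alpha$ minus the number of effects at $\alpha$ that lie in $K''$.

Those effects that are not free are at most $n/50$ independent elements on private cells. The free ones are general in $Q_\alpha$, because the type of $\alpha$ does not occur below $\alpha$. Consequently:
\begin{itemize}
\item $\chi(\alpha)$ is the point of $[0,2|D|]$ nearest to $\eta(\alpha)$;
\item the new effects are independent in $Q_\alpha$ if $\eta(\alpha)\ge0$;
\item together with $P_\alpha$ they span $Q_\alpha$ if $\eta(\alpha)\le2|D|$, and they span it alone if $\eta(\alpha)\le0$.
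\end{itemize}
It therefore suffices to prove that $\ve\eta\le0$ at roots, and that at non-roots $\eta\le2|D|$ if $\ve=1$ and $\eta\ge0$ if $\ve=-1$.

Apart from an error of at most $1$ at a rare vertex,
$$\eta(\alpha)=\sum_\beta\chi(\beta)+\sum_\gamma(n-m(\gamma))-d.$$
Put $\psi(\alpha)=w(\hat\alpha)-c\,w(\alpha)$ and $G(\alpha)=\ve(\psi(\alpha)-\eta(\alpha))$. Substituting \eqref{w1} and \eqref{w2} gives
$$G(\alpha)\ \ge\ \delta+\sum_\beta\ve\bigl(\psi(\beta)-\chi(\beta)\bigr)-\sum_\kappa\ve w(\kappa)-\rho_\alpha,$$
where $\rho_\alpha$ is $1$ if $\alpha$ is rare and $0$ otherwise. For a non-root $\beta$ we have $c/2-2\le\psi(\beta)\le3c/2+2$. So $[\psi(\beta)-c/3,\psi(\beta)+c/3]$ lies in $[0,2|D|]$, and therefore $\ve(\psi(\beta)-\chi(\beta))\ge\min(G(\beta),c/3)$.

Let $r(\alpha)\le1$ be the number of rare vertices in the subtree of $\alpha$. If $\alpha$ has age less than $J$, its subtree has no caps among its cells, and induction gives
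$$G(\alpha)\ge\min(\delta|\alpha|,c/3)-r(\alpha).$$
If $\alpha$ is as in Lemma \ref{types}(3), then $k>5$ and its large child has $\delta|\beta|\ge n$ by Lemma \ref{baker}. Induction then gives $G(\alpha)\ge c/3-6J-7>0$. Thus $G\ge-1$ at all non-roots, which proves what we need there. Also $G\ge-6J-7$ at all roots.

At a root, $\ve\eta(\alpha)=\ve w(\hat\alpha)-c\,\ve w(\alpha)-G(\alpha)$. If $l\ge J+2$, this is at most $2-c+6J+7<0$. If $l=J+1$, it is at most $2-c/3+6J+7<0$. If $l\le J$, then $G(\alpha)\ge0$, so it is less than $1$. Being an integer, it is at most $0$.
\end{proof}

\section{Combining the levels}

On level $l$ we give the letters integer \emph{heights} $\hgt(x)$ that increase with the order. There are two modifications. All letters of $S_l$ have the same height. At a marked vertex, $z$ has a height strictly between those of the core and $y_1'$.

The height of a row is the least height of a left letter in its support. If $z$ occurs there as a member of $S(\tau)$, we use its height at the marked vertex.

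We shall number the rows of each level by $1,\dots,d$. A row \emph{stays} if the row with the same number on the next level has the same support. It \emph{shrinks} if that support consists only of its monomial with left letter $o$. Otherwise it \emph{drops}. On level $k-1$ we declare that plain and reservoir rows stay, and that the others drop to the empty support.

\begin{lemma}\label{schedule}
The rows can be numbered so that the following hold on every level $l$.

{\rm(1)} Only plain, counter and reservoir rows, and pool rows of late epochs, stay. Only counter rows and typed rows of the first sort shrink, and they stay ever after. No counter row drops. If there is a marked vertex, no plain row on a slot and no reservoir row drops.

{\rm(2)} Let $x\ot x'$ belong to a later support of row $i$. If the row stays or shrinks, assume that $x\ot x'$ is not in its present support. Then at each vertex of $\G_l$ where $x$ is live, $\hgt(x)$ is less than the height of the row. The only exception is the $z$-tie at a marked vertex, and its only later monomial is $z\ot v_l$.
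\end{lemma}

\begin{proof}
We match the rows of level $l$ with those of level $l+1\le k-1$. The counter rows always stay, except that they shrink to plain rows when $l=k-2$. A plain row with a main right letter will always stay as long as its left letter remains in the bulk. In particular such a row stays forever if it is on $o$, $z$, a core letter or a slot. When comparing left letters, we treat a slot as one letter, and likewise each set $S_l$.

\smallskip
\emph{Case 1: $l<l_0$.} We make the following assignments.
\begin{itemize}
\item The rows $z\ot v_j$ stay. On level $l_0$ they become plain rows.
\item A plain row stays if its left letter lies in $U_{l+1}$ and its right letter is not in $B$.
\item The typed rows of the first sort shrink to the plain rows $o\ot x$ with $x\in S_{l+1}$.
\item The $z$-tie drops to $z\ot v_l$.
\item If $l=l_0-1$, the rows $o\ot x$ with $x\in B$ drop to new plain rows on $z$ with main right letters.
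\end{itemize}
This accounts for all rows with left letter $o$.

Set aside the plain rows on main letters above $S_{l+1}$. There remain $O(n^{5/3})$ rows, and $O(n^{2/3})$ of these have any given core letter as lowest letter. By Lemma \ref{letters}(3), on $o$ and on each core letter at least $n/(4J^2)$ new plain rows with main right letters are still available. So each remaining row can drop to such a row on a lower letter, where it stays forever. Finally, the rows that were set aside drop to all rows of level $l+1$ not yet matched. These have lower left letters.

\smallskip
In the other two cases we specify the rows that stay. We must then match the \emph{leaving} rows with the equally many \emph{entering} rows, so that each entering row lies entirely below its partner. By Hall's theorem this is possible provided that, for every letter $x$,
\begin{equation}\label{hall}
\#\{\text{leaving rows with a left letter}\le x\}\le\#\{\text{entering rows with all left letters}<x\}.
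\end{equation}

\emph{Case 2: $l$ and $l+1$ lie in the same late epoch.} The plain rows and the sink rows stay. So do all but $f$ of the source rows, and as many pool rows as possible. Thus $f$ sink rows enter, and no row leaves from the sink.

If $x$ is the $N$th element of $U_l$, Lemma \ref{count} shows that the two sides of \eqref{hall} are
$$(c_l-|D_l|)N+O(s)\quad\text{and}\quad f+(c_{l+1}-|D_l|)(N-1)+O(s).$$
The inequality holds because $c_{l+1}\ge c_l=|D_l|+O(s)$ and $f=J^2s$.

Next let $x=S_l$. By Lemma \ref{count} the number of pool rows increases by at most $O(J^6)$. So only $O(J^6)$ entering rows fail to lie below $x$, whereas $f$ leaving rows lie above $x$. This gives \eqref{hall}. If $x$ is the source, all entering rows lie below it.

\smallskip
\emph{Case 3: a late epoch begins at $l+1$.} The plain rows common to both levels stay. It suffices to prove \eqref{hall} with all rows of the two levels in place of the leaving and entering ones. If $x$ is above the new source, the right side is $d$.

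Otherwise we may assume that $x$ is at least the lowest letter live on level $l$. Let $N$ be the number of elements of $U_l$ that are $\le x$. By Lemma \ref{letters}(1), $x$ lies below $S_l$. So the left side is at most $c_lN+n/100+O(s)$. At most $s+1$ of these $N$ elements fail to be elements of $U_{l+1}$ below $x$, and $s+10$ letters are born below $x$. Hence the right side is at least $c_l(N+9)-O(s)$, which is larger.

\smallskip
Part (1) is now clear. For $l\ge l_0$, part (2) holds because all later moves go down in one fixed order. For $l<l_0$ the heights differ from that order only in that $B$, and $z$ at a marked vertex, are raised above the core. Both remain below the main letters. By Case 1, any row of such a level that is not a plain row on a main letter either stays forever, or next changes into a row on $o$, $z$ or the core that stays forever. Those that pass to $z$ are the $z$-tie and some rows of level $l_0-1$, and that level has no marked vertex. This proves (2).
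\end{proof}

\begin{defn}
Let $\Omega_l$ be the vector space of tuples $(r_1,\dots,r_d)$ in which $r_i$ is a combination of the monomials in the supports of row $i$ on the levels $\ge l$.
\end{defn}

Thus $\Omega_1\supset\Omega_2\supset\dots\supset\Omega_k$. A tensor $r=\sum x\ot r_x$ and a vertex $\alpha\in\G_l$ determine the element
$$\alpha\cdot_g r=\sum_x\mu_g(\alpha\ot x)\ot r_x\ \in\ W_{l+1}\ot V.$$

\begin{lemma}\label{limit}
Let $l<k$, let $g'$ be scalars on level $l+1$, and let $R^0\in\Omega_{l+1}$ be general. There are scalars $g(t)$ on level $l$, and a polynomial curve $R(t)\in\Omega_l$ with $R(0)=R^0$, with the following property. For each $\alpha$ and $i$, the term of lowest order in $t$ of $\alpha\cdot_{g(t)}r_i(t)$ is a nonzero multiple of the effect of row $i$ at $\alpha$. The free and reservoir coefficients may be taken as general as Proposition \ref{rank} requires.
\end{lemma}

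\begin{proof}
Put $g(t)(\tau,x)=t^{-4\hgt(x)}$, with the height taken at vertices of type $\tau$. We treat the three kinds of move in turn.

If row $i$ stays, put $r_i(t)=r_i^0$. By Lemma \ref{schedule}(2), the leading term comes from the highest live left letters of its present support. This gives the stated effect for plain and counter rows. It does so for pool and reservoir rows too, with general coefficients, because $R^0$ is general and $S_l$ has a single height.

Suppose that row $i$ drops and has height $h$. Add to $r_i^0$ the monomials $x\ot x'$ of its support, with coefficients $\lambda\,t^{4(\hgt(x)-h)+2}$, where the constants $\lambda$ are at our disposal. At a vertex, the added terms with live left letter have order $-4h+2$. The terms of $r_i^0$ have order at least $-4h+4$. Some terms must override others: the free terms of a typed row of the first sort, and the term $y_I'\ot v$ of the spare row. For these we lower the exponent by $1$.

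We can now choose the constants to give the required kills, ties and general elements, separately for each type where the row is typed or free. A term intended for the letter $z$ at the marked vertex has higher order at the other vertices, where $z$ is lower, so it does no harm. For the $z$-tie at the marked vertex, the term $z\ot v_l$ of $r_i^0$ leads, as required.

If row $i$ shrinks, then $r_i^0$ is a nonzero multiple of its monomial on $o$. Add the other monomials with coefficients $\lambda\,t^{4(\hgt(x)-\hgt(o))}$. Lower the exponent by $1$ for free terms and for the first term of a counter row. The constants can again be chosen as required.

All exponents used are positive, so $R(0)=R^0$.
\end{proof}

\section{Proofs of the main theorems}

\begin{thm}\label{critical}
Let $n$ be large and $3\le k\le2n$.

{\rm(1)} If $d_0\ge d_k$, the generic algebra with $d_0$ relations has $A_k=0$.

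{\rm(2)} If $n^2/4<d_0<d_k$, it has $\dim A_k=a_k$, where $a_k$ is formed from $n$ and $d_0$.
\end{thm}

\begin{proof}
For (1) take $\ve=1$. We may assume $d_0=d$. For (2) take $\ve=-1$, so that $d_0\le d$, and discard throughout the rows numbered above $d_0$.

For $R\in\Omega_l$ and scalars $g$ on level $l$, define the graded right module
$$M_l(g,R)=\bigl(W_l\ot A(R)\bigr)/K_l(g)A(R),$$
generated in degree $0$. When $\ve=1$ and $l=I+2<k$, we also factor out $\omega_{I+2}\ot o$. Put $q_j=0$ in case (1). In case (2) put
$$q_j=\dim K_{j+1}-d_0\dim W_j\qquad(1\le j<k).$$

\smallskip
\emph{Claim.} For each $l$ there are $g$, $R\in\Omega_l$ and, for $l\le j<k$, a set of $q_j$ elements of degree $j-l+2$ in $M_l(g,R)$, such that the submodule they generate contains everything of degree $k-l+1$.

\smallskip
Represent the elements by tensors. The condition is then that a certain matrix is surjective. So if it holds for one pair $(g,R)$, it holds for a dense open set of pairs.

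The claim is trivial for $l=k$. Assume it for $l+1$, and choose a general pair $(g',R^0)$ for which it holds. Take $g(t)$ and $R(t)$ from Lemma \ref{limit}. Let $t\ne0$. Since $A(R(t))$ is quadratic, the part of $M_l(g(t),R(t))$ of positive degree is generated by $W_{l+1}$, subject to the linear relations $\alpha\cdot_{g(t)}r_i(t)$. When $\ve=1$ and $l=I+2$, the generator $\omega_{I+3}$ is also set to zero. Divide each linear relation by its lowest power of $t$. The presentation then makes sense at $t=0$, where the linear relations are the effects of the rows and the algebra is $A(R^0)$.

In case (1), Proposition \ref{rank}(2) shows that the module at $t=0$ is a quotient of $M_{l+1}(g',R^0)$. Indeed, the only relation that may be missing involves only the generator $\omega_{I+3}$, which is zero.

In case (2), the effects span a subspace of codimension $q_l$ in $K_{l+1}(g')$, by Proposition \ref{rank}(1). Adding $q_l$ linear relations therefore gives $M_{l+1}(g',R^0)$.

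In both cases, after we add the elements provided by the claim for $l+1$, the required component vanishes at $t=0$. Hence it vanishes for all but finitely many $t$. Since $F$ is infinite, this proves the claim.

\smallskip
Now $K_1=0$, so $M_1(g,R)=A(R)$. The condition in the claim for $l=1$ is open in the whole space $(V\ot V)^{d_0}$. Hence for generic $R$,
$$\dim A_k\le\sum_{j=1}^{k-1}q_j\dim A_{k-j-1}.$$
This proves (1).

For (2) we use induction on $k$, the degrees up to $2$ being trivial. We may then replace $\dim A_{k-j-1}$ by $a_{k-j-1}$. Let $b_j$ be the number of cells on level $j$, with $b_0=1$. Then $b_1=n$, $b_k=0$ and $q_j=nb_j-d_0b_{j-1}-b_{j+1}$. Hence
$$\Bigl(\sum_{j\le k}b_jt^j\Bigr)(1-nt+d_0t^2)\equiv1-\sum_{j=1}^{k-1}q_jt^{j+1}\pmod{t^{k+1}}.$$
Divide by $1-nt+d_0t^2$ and compare coefficients of $t^k$. This gives $\sum_jq_ja_{k-j-1}=a_k$, so $\dim A_k\le a_k$. The opposite inequality follows from the exact sequence
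\begin{equation}\label{seq}
A_{k-2}\ot F^{d_0}\longrightarrow A_{k-1}\ot V\longrightarrow A_k\longrightarrow0.
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $d\le n^2/4$ is due to Anick \cite{An}, and the case $d\ge n^2$ is trivial. Otherwise let $k$ be the first index with $a_k\le0$, so that $3\le k\le2n$. Theorem \ref{critical}(2) gives $\dim A_j=a_j$ for $j<k$, and Theorem \ref{critical}(1) gives $A_k=0$. Every requirement that $n$ be large was effective and independent of $k$, $d$ and $F$.
\end{proof}

Corollary \ref{nilp} follows at once, since $a_1,\dots,a_k$ are all positive exactly when $d<d_k$.

\begin{proof}[Proof of Corollary \ref{koszul}]
By Theorem \ref{main} and a dimension count, the left map of \eqref{seq} is injective in all degrees below $k$. In degree $k$ its kernel has dimension $d\,a_{k-2}-n\,a_{k-1}=-a_k$. So in a minimal free resolution of $F$, the third term has no generators of degree less than $k$ and has exactly $-a_k$ generators of degree $k$. The first two terms are linear. Since $a_3\ge0$ we have $k>3$, so these new generators lie off the diagonal.
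\end{proof}

\end{document}
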